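# The Price of Measuring Depth of Graphs and Matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tree-depth, the model for all depth measures of matroids, can be computed in time $2^{O(d^2)}n$, where $d$ is its value. We prove that the quadratic exponent is optimal under the Exponential Time Hypothesis. We also rule out running time $f(t)\,n^{o(t)}$ on graphs of tree-width $t$. Both bounds carry over to the eight recursive depth measures of matroids studied by Balabán, Hliněný, Jedelský, and Pekárková, and we prove their conjecture that branch-depth and c\*d\*-depth are NP-hard. Finally, we show that row operations make depth much harder to compute. The least dual tree-depth of a matrix row-equivalent to a given one cannot be found in time $2^{2^{o(d)}}n^{O(1)}$ over the rationals, nor in time $2^{2^{o(\sqrt d)}}n^{O(1)}$ over any finite field.

## 1 Introduction

Tree-depth is a basic parameter of sparsity theory [16] and of block-structured integer programming. Chan et al. [5] and Briański et al. [4] showed that its matroid relatives determine the least primal, dual, and incidence tree-depth that a constraint matrix can reach by row operations. Balabán, Hliněný, Jedelský, and Pekárková [1] recently organised these relatives into a family of eight recursively defined measures and compared them with the branch-depth of DeVos, Kwon, and Oum [9].

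To exploit small depth, one first has to find it. Seven of the eight measures are NP-hard to compute and fixed-parameter tractable over finite fields [1, 4, 5]. Hardness of the eighth measure and of branch-depth is Conjecture 7.1 of [1]. These results leave open how the running time must depend on the depth.

To our knowledge, this has been open even for graphs. In 2014, Reidl, Rossmanith, Sánchez Villaamil, and Sikdar [17] showed how to decide whether an $n$-vertex graph has tree-depth at most $d$ in time $2^{O(d^2)}n$, and in time $2^{O(dt)}n$ given a tree-decomposition of width $t$. Later work reduced the space [15] and improved approximations [8], but the exponent $d^2$ remained. The strongest lower bound, due to Bonnet, Neuen, and Sokołowski [3], excludes time $2^{o(n)}$ and hence only $2^{o(d)}n^{O(1)}$.

We close this gap by showing that the algorithm of Reidl et al. has the optimal exponent. We then show that the eight matroid measures all contain tree-depth as a special case, and we prove the conjecture of [1]. For c\*-depth, which corresponds to optimal dual tree-depth, we obtain doubly exponential lower bounds.

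## 2 Basic terminology and notation

We write $[k]=\{1,\dots,k\}$ and use $A-B$ for set difference.

### 2.1 Graphs

A *ranking* of a graph assigns positive integers, called *ranks*, to its vertices so that every connected subgraph has exactly one vertex of maximum rank. The tree-depth $\operatorname{td}(G)$ is the least $d$ for which $G$ has a ranking with ranks in $[d]$, see [2, 16]. The empty graph has tree-depth $0$. We have $\operatorname{td}(G)\le |S|+\operatorname{td}(G-S)$ for every vertex set $S$. A path can be ranked with $k$ given ranks if and only if it has at most $2^k-1$ vertices.

### 2.2 Matroids

The rank function is $r$, and $\lambda(A)=r(A)+r(E-A)-r(E)$. Disjoint sets $A,B$ are *skew* if $r(A\cup B)=r(A)+r(B)$. In a represented matroid, $\langle A\rangle$ is the linear span of $A$.

A *c\*-transformation* replaces $M^+\setminus f$ by $M^+/f$, where $f$ is neither a loop nor a coloop of $M^+$. The inverse operation is a *d\*-transformation*. Each measure of [1] allows at most one of element contraction (c) and c\*, and at most one of element deletion (d) and d\*, with at least one operation allowed. Its value is $1$ on matroids with at most one element, and the maximum over the components on disconnected matroids. Otherwise, it is one plus the least value after one allowed operation.

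We denote c-depth, c\*-depth, d\*-depth, and c\*d\*-depth by $\mathrm{cd}$, $\mathrm{c^*d}$, $\mathrm{d^*d}$, and $\mathrm{c^*d^*d}$, and use four facts.

- **(M1)** Duality exchanges c with d. The measures $\mathrm{c^*d}$, $\mathrm{d^*d}$, and $\mathrm{c^*d^*d}$ are minor-monotone [1, Section 5.2].
- **(M2)** The six measures that allow c or c\* lie between $\mathrm{c^*d^*d}$ and $\mathrm{cd}$ [1, Sections 4.3 and 5.3].
- **(M3)** If $M'$ is a c\*- or d\*-transformation of $M$, then $\mathrm{c^*d^*d}(M)\le 1+\mathrm{c^*d^*d}(M')$. The same holds for $\mathrm{c^*d}$ and c\*-transformations. For disconnected $M$, apply the definition to each component and use (M1).
- **(M4)** If $N$ is represented and has at least two elements, then
$$\mathrm{d^*d}(N)=\min_{(A,B)}\Big(\lambda(A)+\max\{\mathrm{d^*d}(N|A),\ \mathrm{d^*d}(N|B)\}\Big),$$
where $(A,B)$ ranges over partitions into two nonempty sets.

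In (M4), the inequality $\ge$ is the dual of [1, Lemma 5.3]. For $\le$, contract a basis of $\langle A\rangle\cap\langle B\rangle$ in a representation of $N^*$ and use (M3).

A *branch-depth decomposition* is a tree whose leaves are the elements of the matroid. The width of an inner node $v$ is the maximum of $\lambda$ over all unions of the parts obtained by removing $v$. The branch-depth $\operatorname{bd}(M)$ is the least $k$ admitting a decomposition with radius and all widths at most $k$.

### 2.3 The complexity assumption

The *Exponential Time Hypothesis* (ETH) states that, for some $\gamma>0$, 3-SAT with $n$ variables cannot be solved in time $O(2^{\gamma n})$.

Call a formula *tidy* if each clause has at most three distinct variables, either all positive or all negated, and each variable occurs in at most five clauses. ETH implies the same statement for tidy formulas. Indeed, by the sparsification lemma [12] and the usual copying of variables, we may assume that each variable occurs in at most three clauses. Then replace each literal $\neg x$ by a new variable $x'$, and add the clauses $x\vee x'$ and $\neg x\vee\neg x'$.

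## 3 Technical overview

**Tree-depth of graphs.** Our main result is proved in Section 4.

**Theorem 3.1.** *Assume ETH. No algorithm decides whether an $n$-vertex graph has tree-depth at most $d$*

*(a) in time $2^{o(d^2)}n^{O(1)}$, or*

*(b) in time $f(t)\,n^{o(t)}$ for any function $f$, given a tree-decomposition of width $t$.*

Part (a) matches [17]. Tree-depth is computable in polynomial time for every fixed tree-width [2], and part (b) shows that the degree of the polynomial must grow.

The proof stores a $b$-bit number in the position of one high-ranked vertex on a path of length $2^b$. Where several paths meet, a ranking exists precisely when the lengths of the remaining pieces satisfy a linear inequality. This lets us copy, split, and test binary words. A hierarchy of cliques forces exactly one cut on each path, and $\kappa$ words can be handled with $O(\kappa+b)$ ranks. Thus depth $d$ suffices to encode $\Omega(d^2)$ Boolean variables.

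We use the lists of visible ranks from the algorithms for ranking trees [13, 18]. Packing many variables into few words is a standard device in lower bounds of type (b), see [6].

**The recursive measures.** Let $K(G)$ be the cycle matroid of the graph obtained from $G$ by adding a new vertex joined to each old vertex by two parallel edges.

**Theorem 3.2.** *For every simple graph $G$, the c-, c\*-, cd-, c\*d-, cd\*-, and c\*d\*-depth of $K(G)$, and the d- and d\*-depth of $K(G)^*$, are all equal to $\operatorname{td}(G)+1$.*

The branch-width of $K(G)$ is $O(t)$ when $G$ has tree-width $t\ge1$. Hence both parts of Theorem 3.1 hold for all eight measures on regular matroids, with branch-width in place of tree-width.

**Branch-depth.** Tree-depth is NP-hard [2], so Theorem 3.2 gives one half of the conjecture of [1]. Section 5.2 gives the other half.

**Theorem 3.3.** *Computing branch-depth and computing c\*d\*-depth are both NP-hard, even for graphic matroids.*

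**Connection to Integer Programming.** Except when all elements are loops or coloops, the least dual tree-depth of a matrix row-equivalent to $A$ equals $\mathrm{c^*d}(M(A))-1$, see [5] and [1, Section 4.4]. The dual tree-depth of $A$ itself can be computed in time $2^{O(d^2)}$ times a polynomial. Optimising it over row operations is much harder.

**Theorem 3.4.** *Assume ETH. Given a matrix $A$ of encoding size $n$ and an integer $d$, one cannot decide whether $\mathrm{c^*d}(M(A))\le d$*

*(a) in time $2^{2^{o(d)}}n^{O(1)}$ over the rationals, or*

*(b) in time $2^{2^{o(\sqrt d)}}n^{O(1)}$ over any fixed finite field.*

*The same holds for d\*-depth.*

## 4 The lower bound for tree-depth

### 4.1 Rankings with thresholds

Suppose that every vertex $v$ has a *threshold* $\rho(v)\in[d]$. A ranking is *admissible* if each vertex has rank at least its threshold.

**Lemma 4.1.** *Obtain $G'$ from $G$ by attaching $d$ pendant paths, each with $2^{\rho(v)-2}$ new vertices, to every vertex $v$ with $\rho(v)\ge2$. Then $\operatorname{td}(G')\le d$ if and only if $G$ has an admissible ranking with ranks in $[d]$.*

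*Proof.* Each path attached to $v$ has tree-depth $\rho(v)-1$. An admissible ranking therefore extends to $G'$, using ranks below $\rho(v)$ on these paths.

Conversely, suppose that $v$ has rank less than $\rho(v)$ in a ranking of $G'$. The maximum rank on each attached path is at least the rank of $v$. Considering $v$ together with one or two of the paths shows that these $d$ maxima and the rank of $v$ are pairwise distinct. So more than $d$ ranks are used. ∎

A *spider* consists of a *centre* and disjoint, possibly empty, paths called *legs*, each joined to the centre by one end.

**Lemma 4.2.** *Let a spider have legs $L_0,L_1,\dots,L_k$ with $z,x_1,\dots,x_k$ vertices. For $i\ge1$, let the vertices of $L_i$ have threshold $a_i+1$, and let all other thresholds be $1$. Suppose that no two of the numbers $X_i=x_i2^{a_i}$ have a binary digit $1$ in the same position. Then an admissible ranking with ranks in $[h]$ exists if and only if*
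$$z+\sum_{i=1}^k X_i\le 2^h-2 .$$

*Proof.* In a ranked leg, call a vertex and its rank *visible* if all vertices between it and the centre have smaller rank. The *weight* of the leg is the sum of $2^{s-1}$ over its visible ranks $s$. Rankings of the legs and a rank $c$ of the centre form a ranking of the spider if and only if

(∗) $c$ is visible in no leg, and no rank greater than $c$ is visible in two legs.

A leg with $x$ vertices, all of rank greater than $a$, has weight at least $x2^a$. Indeed, a visible vertex of rank $s$ and the vertices following it before the next visible one number at most $2^{s-1-a}$. Equality is attained by giving the $j$-th vertex from the far end the rank $a+1+\nu$, where $2^\nu$ is the largest power of two dividing $j$.

Put $X=\sum X_i$. Suppose that an admissible ranking exists, and let $\omega_0,\dots,\omega_k$ be the weights of the legs. Put $q=2^{c-1}$. By (∗),
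$$\sum_{i=0}^k\lfloor\omega_i/q\rfloor\le 2^{h-c+1}-2 .$$
The $X_i$ have disjoint digits, so $\lfloor X/q\rfloor=\sum_i\lfloor X_i/q\rfloor$. Hence
$$z+X\le q(2^{h-c+1}-2)+2(q-1)=2^h-2 .$$

Conversely, suppose that $z<2^h-1-X$. Let $2^{c-1}$ be the highest binary digit in which these two numbers differ. Then $z$ and $X$ both have digit $0$ there, and they have no common digit $1$ above it. Rank the legs with weights exactly $z,X_1,\dots,X_k$, and give the centre rank $c$. Then (∗) holds. ∎

### 4.2 Register systems

**Definition 4.3.** A *register system* with word length $b$ consists of *registers* and directed *links* between them, with loops and parallel links allowed.

- Each register $R$ has a nonempty integer range $[l_R,u_R]\subseteq[0,2^b-1]$.
- Each link has a *label*, which is a nonempty interval of positions in $\{0,\dots,b-1\}$.
- The links entering a register have disjoint labels, and so do the links leaving it.

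A *solution* gives each register a value in its range, and each link a nonnegative integer whose binary digits vanish outside its label. The value of each register must equal both the sum on its entering links and the sum on its leaving links.

Thus a link copies the digits in its label from one register to another.

We view a system as a directed network. A register $R$ has two *ports* $R^-$ and $R^+$, joined by an arc from $R^-$ to $R^+$ called its *bus*. A link from $R$ to $S$ is an arc from $R^+$ to $S^-$. Solutions are circulations with the prescribed values allowed on each arc.

A *layout* is a rooted tree whose leaves are the ports and whose inner nodes have two children each. An arc *crosses* at the lowest common ancestor of its ends. Let $w_v$ be the number of arcs crossing at $v$.

- The *cost* of the layout is the maximum, over root-to-leaf paths, of $\sum(2w_v+1)$ taken over the inner nodes of the path.
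- Its *width* is the maximum, over nodes $v$, of the number of arcs that cross at $v$ or have exactly one end below $v$.

**Lemma 4.4.** *Given a tidy formula with $n$ variables and a power of two $\kappa$ with $2\le\kappa\le\sqrt n$, one can construct in polynomial time a register system that has a solution if and only if the formula is satisfiable. Its word length is $O(n/\kappa)$, and it comes with a layout of width $O(\kappa)$ and cost $O(n/\kappa)$.*

*Proof.* Colour the variables greedily with $11$ colours so that the variables of each clause get distinct colours. Cut the colour classes into groups of size at most $\kappa$. At most $b=\lceil n/\kappa\rceil+11$ groups are needed. Give each group its own *position* in $\{0,\dots,b-1\}$, and give the variables of a group distinct *lanes* in $\{0,\dots,\kappa-1\}$. A variable is determined by its lane and position, and the variables of a clause have distinct positions.

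The *type* of a clause is the triple of lanes of its variables, with a lane repeated if the clause is short. Encode a type by interleaving the binary expansions of its three coordinates. Sort the clauses lexicographically by this code. In each lane, arrange the occurrences of its variables cyclically in the order of their clauses.

*The system.* Each occurrence $o$ gets a register $R_o$ with range $[0,2^b-1]$. Each clause $C$ gets a register $R_C$. Let $W_C$ be the sum of $2^p$ over the positions $p$ of its variables. The range of $R_C$ is $[1,W_C]$ if $C$ is positive, and $[0,W_C-1]$ if $C$ is negated.

Suppose that $o$ is an occurrence in $C$ of a variable with position $p$, and that $o'$ is the next occurrence in the same lane. Add the following links, omitting those with empty labels:

- two links from $R_o$ to $R_{o'}$, with labels $[0,p-1]$ and $[p+1,b-1]$;
- a link from $R_o$ to $R_C$ and a link from $R_C$ to $R_{o'}$, both with label $\{p\}$.

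In a solution, $R_o$ and $R_{o'}$ agree in every digit. So each lane carries a single word, and these words define a truth assignment. The register $R_C$ holds the digits of the variables of $C$ and zeros elsewhere. Its range says precisely that $C$ is satisfied. Conversely, every satisfying assignment defines a solution in this way.

*The layout.* The *block* of a clause consists of the at most eight ports of its own register and of the registers of its occurrences. Consider consecutive clauses involving $\ell$ lanes. Their occurrences form an interval in each lane. Therefore at most $6\ell$ arcs have exactly one end in the union of their blocks.

Split the clauses recursively according to the $3\log_2\kappa$ digits of their codes. A set obtained after $j$ splits is consecutive and involves at most $3\kappa2^{-\lfloor j/3\rfloor}$ lanes. These levels contribute a geometric sum $O(\kappa)$ to the cost.

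At most $5b$ clauses have any one type, and they involve at most three lanes. Split off their blocks one at a time, in order, and then split each block into ports. This adds $O(b)$ levels with $O(1)$ crossing arcs each. Finally, suppress trivial splits. The width is $O(\kappa)$, and the cost is $O(\kappa+b)=O(n/\kappa)$. ∎

### 4.3 From registers to graphs

**Lemma 4.5.** *Let a register system have word length $b$ and a layout of cost $\eta$ and width $\omega$. Put $d=b+1+\eta$. In time $2^{O(d)}$ times a polynomial, one can construct a graph, with a tree-decomposition of width $O(\omega)$, whose tree-depth is at most $d$ if and only if the system has a solution.*

*Proof.* By Lemma 4.1, it suffices to construct a graph $G$ with thresholds, since pendant paths do not affect the bound on tree-width.

Put $h(\text{root})=d$, and put $h(s)=h(v)-2w_v-1$ for both children $s$ of an inner node $v$. Then $h(x)\ge b+1$ for every port $x$.

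**Construction.** Thresholds not specified below are $1$.

1. Each port $x$ has a vertex $c_x$, its *centre*.
2. Each arc has a path, its *wire*, with one end assigned to each of its two ports. The bus of $R$ has $u_R-l_R+1$ vertices. A link with label $[a,a+k-1]$ has $2^k$ vertices, all with threshold $a+1$.
3. Each end of a link wire is adjacent to the centre of its port. Each end of a bus wire is joined to the centre of its port through a path of new vertices, called a *stem*. Let $W_R$ be the sum of $2^i$ over all positions $i$ in the labels of links leaving $R$. The stems at $R^-$ and $R^+$ have, respectively,
$$2^{h(R^-)}-2-u_R\qquad\text{and}\qquad 2^{h(R^+)}-2-W_R+l_R$$
vertices. Both numbers are nonnegative, and an empty stem means a direct edge.
4. Each node $s$ with parent $v$ has a clique $Q_s$, its *hub*, with $w_v+1$ vertices of threshold $h(s)+1$. If $s$ is a port, then $Q_s$ is completely joined to $c_s$. Otherwise, it is completely joined to the hubs of the children of $s$.
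5. For every wire crossing at $v$ and each child $s$ of $v$, the end of the wire belonging to the port below $s$ is completely joined to $Q_s$.

For a tree-decomposition, use the layout tree. The bag of $v$ contains the hubs of $v$ and its children. It also contains the centres of the ports below $v$ incident with an arc that crosses at or above $v$. These bags have size $O(\omega)$. A wire crossing at $v$, together with its stems, is a path whose outside neighbours all lie in the bag of $v$. It can be added using two more vertices per bag.

**Cuts and values.** Choose a *cut vertex* $z_e$ on the wire of an arc $e$, and let $y$ vertices of the wire lie strictly on the side of its head. Define
$$f_e=\begin{cases}l_R+y&\text{if $e$ is the bus of $R$,}\\ y\,2^a&\text{if $e$ is a link whose label starts at $a$.}\end{cases}$$
This is a bijection between the choices of $z_e$ and the values allowed on $e$.

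Suppose that cut vertices have been chosen on all wires crossing at proper ancestors of a node $v$. The *region* $G_v$ is the subgraph induced by

- the hubs of proper descendants of $v$,
- the centres and stems of ports below $v$,
- the wires with both ends below $v$, and
- for each wire with exactly one end below $v$, its part strictly on that side of the cut vertex.

The region of the root is $G$. Let $v$ have children $s,t$, and choose cut vertices on the wires crossing at $v$. Removing them from $G_v$ leaves the two sets $Q_s\cup G_s$ and $Q_t\cup G_t$, with no edges between them.

The region of a port is a spider to which Lemma 4.2 applies. Let $f$ be the value on the bus of $R$.

- At $R^-$, the leg containing the stem has $2^{h(R^-)}-2-f$ vertices, and the other legs contribute the sum on the entering links.
- At $R^+$, the leg containing the stem has $2^{h(R^+)}-2-W_R+f$ vertices, and the other legs contribute $W_R$ minus the sum on the leaving links.

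In both cases we obtain:

(†) *The region of a port $x$ has an admissible ranking with ranks in $[h(x)]$ if and only if the inflow at $x$ is at most the outflow.*

**A solution gives a ranking.** Choose the cut vertices according to the solution, and rank the regions of the ports by (†). At an inner node $v$ with children $s,t$, give each of $Q_s,Q_t$ the $w_v+1$ ranks just above $h(s)=h(t)$. Give the $w_v$ cut vertices crossing at $v$ the remaining ranks up to $h(v)$, one each. These exceed $b$, so they respect the thresholds. By induction, each $G_v$ has an admissible ranking with ranks in $[h(v)]$.

**A ranking gives a solution.** Fix an admissible ranking of $G$ with ranks in $[d]$. We choose cut vertices from the root downwards, maintaining that all ranks in $G_v$ are at most $h(v)$.

Let $v$ have children $s,t$, and put $w=w_v$. Each of $Q_s,Q_t$ uses $w+1$ distinct ranks from the interval
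$$I=[h(v)-2w,\ h(v)],$$
which has $2w+1$ members. So the hubs share a rank. Let $\mu$ be the largest shared rank, attained at $q_s\in Q_s$ and $q_t\in Q_t$.

On each wire $e$ crossing at $v$, let $z_e$ be the vertex of maximum rank. The wire connects $q_s$ to $q_t$, so $z_e$ has rank greater than $\mu$. The $w$ vertices $z_e$ have distinct ranks, since any two of the wires are connected through $q_s$. Their ranks also differ from all ranks in $Q_s\cup Q_t$, since each of these hub vertices is adjacent to each of the wires.

Let $a_s$ and $a_t$ count the vertices of rank greater than $\mu$ in the two hubs. We have found $w+a_s+a_t$ distinct ranks of $I$ above $\mu$. The hub $Q_s$ uses another $w+1-a_s$ ranks of $I$. Hence $a_t=0$, and symmetrically $a_s=0$. It follows that the vertices $z_e$ use exactly the top $w$ ranks of $I$, and that each hub uses exactly the other $w+1$.

Let $D$ be a component of $G_s$. It contains a vertex completely joined to $Q_s$, namely $c_s$ or a hub vertex of a child of $s$. Suppose that the maximum rank in $D$ lies in $I$.

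- If it is the rank of some $q\in Q_s$, then $D$ together with $q$ is connected and has two vertices of maximum rank.
- Otherwise, it is the rank of some $z_e$. Then $D$ together with $q_s$ and the wire of $e$ is connected and has two vertices of maximum rank.

Both cases are impossible. So all ranks in $G_s$ are at most $h(s)$, and the same holds for $t$.

At the end, (†) shows that the inflow is at most the outflow at every port. The total inflow equals the total outflow, so equality holds everywhere. Thus the values $f_e$ form a solution. ∎

*Proof of Theorem 3.1.* By Lemmas 4.4 and 4.5, there is an absolute constant $C$ with the following property. A tidy formula with $m$ variables can be turned, in time $2^{Cm/\kappa}$, into an equivalent instance of tree-depth with
$$n\le 2^{Cm/\kappa},\qquad d\le Cm/\kappa,\qquad t\le C\kappa .$$

For (a), take the largest power of two $\kappa\le\sqrt m$. Then $d=O(\sqrt m)$ and $n=2^{O(\sqrt m)}$, so time $2^{o(d^2)}n^{O(1)}$ is $2^{o(m)}$.

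For (b), fix $\varepsilon>0$ and take a sufficiently large constant $\kappa$. Both the reduction and the assumed algorithm then run in time $O(2^{\varepsilon m})$.

Either conclusion contradicts ETH. ∎

## 5 Depth measures of matroids

### 5.1 The family of recursive measures

The following lemma is modelled on [1, Lemma 5.3], which treats c\*-transformations alone. We need to handle sequences that mix both kinds of transformation.

**Lemma 5.1.** *Every connected matroid $M$ with at least two elements has a partition $(A,B)$ into nonempty sets such that*
$$\mathrm{c^*d^*d}(M|A')\le\mathrm{c^*d^*d}(M)-\lambda_M(A)$$
*for every $A'\subseteq A$ skew to $B$. The same holds with $A$ and $B$ exchanged.*

*Proof.* Unfolding the definition gives a sequence $M=N_0,N_1,\dots,N_k$ of c\*- and d\*-transformations such that $N_k$ is disconnected and $\mathrm{c^*d^*d}(M)=k+\mathrm{c^*d^*d}(N_k)$. Choose $(A,B)$ with $\lambda_{N_k}(A)=0$.

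Consider the two sequences $N_i|A'$ and $(N_i/B)|A'$. Both start at $M|A'$ and end at $N_k|A'$. We show that one of them changes at most $k-\lambda_M(A)$ times.

For step $i$, put $\epsilon_i=1$ if it is a d\*-transformation and $\epsilon_i=-1$ otherwise. The rank of a set $X$ changes by $\epsilon_i\delta_i(X)$, where $\delta_i$ is a monotone function with values in $\{0,1\}$ and $\delta_i(E)=1$. Put
$$a_i=\delta_i(A'),\qquad b_i=\delta_i(A'\cup B)-\delta_i(B).$$
The first sequence undergoes a transformation if $a_i=1$ and is unchanged otherwise. The number $b_i$ plays the same role for the second sequence. The total changes of rank agree, so $\sum_i\epsilon_i(a_i-b_i)=0$. Therefore
$$\frac12\sum_i(a_i+b_i)=\sum_{\epsilon_i=1}a_i+\sum_{\epsilon_i=-1}b_i. \tag{1}$$

Step $i$ changes $\lambda(A)$ by $\epsilon_i(\delta_i(A)+\delta_i(B)-1)$. If $\epsilon_i=1$ and $a_i=1$, then $\delta_i(A)=1$. If $\epsilon_i=-1$ and $b_i=1$, then $\delta_i(B)=0$. So no step counted on the right of (1) decreases $\lambda(A)$.

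At least $\lambda_M(A)$ steps do decrease it. Hence $\sum a_i$ or $\sum b_i$ is at most $k-\lambda_M(A)$. Now (M3) and (M1) give
$$\mathrm{c^*d^*d}(M|A')\le k-\lambda_M(A)+\mathrm{c^*d^*d}(N_k).$$
The argument is symmetric in $A$ and $B$. ∎

*Proof of Theorem 3.2.* Represent $K(G)$ by two copies of each unit vector $e_v$, $v\in V(G)$, and by a vector $e_u-e_v$ for each edge $uv$. Contracting $e_v$ gives $K(G-v)$, up to loops and additional copies of unit vectors. Induction, allowing such additional copies, yields $\mathrm{cd}(K(G))\le\operatorname{td}(G)+1$.

By (M1) and (M2), it remains to prove $\mathrm{c^*d^*d}(K(G))\ge\operatorname{td}(G)+1$. We use induction on the size of $V=V(G)$. We may assume that $G$ is nonempty and connected, so that $K(G)$ is connected. Take $(A,B)$ from Lemma 5.1.

Choose $U_A\subseteq V$ whose unit vectors form a basis modulo $\langle B\rangle$. Choose $U_B$ similarly modulo $\langle A\rangle$. The unit vectors of $U_A$ belong to $A$ and those of $U_B$ belong to $B$, so the two sets are disjoint.

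There is no edge $uv$ with $u\in U_A$ and $v\in U_B$. Such an edge in $A$ would give $e_v\in\langle A\rangle$, and in $B$ it would give $e_u\in\langle B\rangle$. Moreover,
$$|V-U_A-U_B|=r(A)+r(B)-|V|=\lambda(A)\ge1 .$$

The span of the elements of $K(G[U_A])$ meets $\langle B\rangle$ trivially. These elements therefore form a subset of $A$ skew to $B$, and the same holds on the other side. By induction and Lemma 5.1,
$$\operatorname{td}(G)\le\lambda(A)+\max\{\operatorname{td}(G[U_A]),\operatorname{td}(G[U_B])\}\le\mathrm{c^*d^*d}(K(G))-1 .\qquad∎$$

### 5.2 Branch-depth

The *boundary* of an edge set $X$ in a graph consists of the vertices incident with edges both in and outside $X$. The branch-width $\operatorname{bw}(G)$ of a graph is defined using the sizes of boundaries, and computing it is NP-hard [19]. If $G$ has a cycle of length at least two, then the branch-width of $M(G)$, measured by $\lambda$, equals $\operatorname{bw}(G)-1$ [10, 14].

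*Proof of Theorem 3.3.* Only branch-depth remains. Let $G$ be a simple graph with $m$ edges and no isolated vertices, and let $2\le k\le m$. Put $t=m+2$.

Construct $G'$ from the vertex set $V(G)$ by adding a set $H$ of $t$ new vertices. For every edge $e=uv$ of $G$, add a set $P_e$ of $3(k+t+1)$ further vertices, each adjacent precisely to $H\cup\{u,v\}$. We claim that
$$\operatorname{bd}(M(G'))\le k+t-1\iff\operatorname{bw}(G)\le k .$$

Suppose that $G$ has a branch-decomposition of width at most $k$. Give the leaf $e$ one child for every $p\in P_e$, and give that child the edges at $p$ as leaves. The radius is at most $m+2\le k+t-1$.

A nontrivial union of parts at a node corresponding to some $p$ is a subset of the edges at $p$, or its complement. Its value of $\lambda$ is at most $t+1$. At every other node, such a union has a boundary of size at most $k+t$, so $\lambda\le k+t-1$. This proves one direction.

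Conversely, suppose that $\operatorname{bd}(M(G'))\le k+t-1$. Refining the nodes of a decomposition into subcubic trees bounds the branch-width of $M(G')$ by the same number. So $G'$ has a branch-decomposition $T$ of width at most $k+t$.

For $e=uv$, mark one edge at each vertex of $P_e$. Some edge $f_e$ of $T$ has at least $k+t+1$ of these marks on each side. Each side therefore contains all edges at some vertex of $P_e$. In particular, every vertex of $H\cup\{u,v\}$ is incident with edges on both sides of $f_e$.

For every $e$, subdivide $f_e$ and attach a new leaf representing $e$. Take the subtree spanning these leaves and suppress nodes of degree two. This is a branch-decomposition of $G$.

Consider an edge of the subtree lying between two attachment points. Its boundary in $G'$ contains $H$, and also every vertex of its boundary in $G$. The latter boundary thus has size at most $k$. The pendant edges have boundaries of size at most $2\le k$. Hence $\operatorname{bw}(G)\le k$. ∎

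### 5.3 The cost of row operations

By duality, it suffices to prove Theorem 3.4 for d\*-depth. For a represented matroid $N$, put $\sigma_N(X)=\mathrm{d^*d}(N|X)-1$. This function is monotone and vanishes on sets with at most one element. By (M4),
$$\sigma_N(X)=\min_{(A,B)}\Big(r(A)+r(B)-r(X)+\max\{\sigma_N(A),\sigma_N(B)\}\Big), \tag{2}$$
where $(A,B)$ ranges over partitions of $X$ into nonempty sets. In particular, adding one element increases $\sigma_N$ by at most one.

**Lemma 5.2.** *Let $P$ be a simple represented matroid of rank at most three, with $3\cdot2^j$ elements, $j\ge1$, and with no four collinear points. Then $\sigma_P(E(P))\le3j-1$ if and only if $E(P)$ can be partitioned into three-point lines.*

*Proof.* A three-point line has $\sigma_P=1$, and the union of two disjoint ones has $\sigma_P\le2$. Each halving step in (2) costs at most $3$. So a partition into lines gives the bound $3(j-1)+2$.

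For the converse, let $g(0),\dots,g(4)$ be $3,4,6,7,9$, and let $g(D)=2g(D-3)$ for $D\ge5$. We show by induction on $D$ that $\sigma_P(X)\le D$ implies $|X|\le g(D)$.

A set of rank two with $\sigma_P\le D$ has at most $s_D$ elements, where $s_0=2$ and $s_D=3$ for $D\ge1$. If $X$ has rank three, an optimal partition in (2) gives one of the following bounds, each applicable only when its arguments are nonnegative.

| Ranks of the parts | Bound on the size of $X$ |
|---|---|
| $1,2$ | $1+s_D$ |
| $2,2$ | $2s_{D-1}$ |
| $3,1$ | $g(D-1)+1$ |
| $3,2$ | $g(D-2)+s_{D-2}$ |
| $3,3$ | $2g(D-3)$ |

All these bounds are at most $g(D)$. For $D=2$, equality is possible only in the second row, with two three-point lines. For $D\ge5$, it is possible only in the last row, with both parts attaining $g(D-3)$. Since $g(3j-1)=3\cdot2^j$, induction on $j$ yields the partition. ∎

It is NP-complete to decide whether the edges of a simple tripartite graph can be partitioned into triangles [7]. We encode triangles as zero-sum triples, following the idea of [11], and use the classical collinearity rule on a cubic curve.

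**Lemma 5.3.** *Let $G$ be a simple tripartite graph with $n$ vertices. Over any field with at least $Cn^5$ elements, where $C$ is an absolute constant, there is a simple matroid $P$ on $E(G)$, represented by a matrix with three rows, whose three-point lines are the triangles of $G$ and which has no longer lines. Over the rationals, or over a finite field of polynomial size, it can be constructed in polynomial time.*

*Proof.* Choose field elements $x_v$, $v\in V(G)$, so that an integer relation $\sum c_vx_v=0$ with $\sum|c_v|\le6$ holds only if all its coefficients vanish in the field. They can be chosen greedily, since each step excludes $O(n^5)$ values.

Orient the edges cyclically between the three parts, and put $t_e=x_u-x_v$ for an edge $e$ directed from $u$ to $v$. These values are distinct. A triangle has sum zero. Conversely, three distinct edges with sum zero have no vertex of degree one, so they form a triangle.

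Represent $e$ by $(1,t_e,t_e^3)^{\mathsf T}$. The determinant of three such columns is their Vandermonde determinant times $t_e+t_f+t_g$. So three points are collinear exactly when their edges form a triangle, and two points determine the third. ∎

*Proof of Theorem 3.4(a).* We may assume that the number of edges is divisible by three. Add disjoint triangles until it is $3\cdot2^j$ for some $j\ge1$. Lemmas 5.2 and 5.3 then give a polynomial reduction from an NP-complete problem with $d=3j=O(\log n)$. An algorithm as in (a) would solve 3-SAT on $m$ variables in time $2^{m^{o(1)}}$. ∎

For a fixed finite field, we first work over an extension and then descend to the base field.

**Lemma 5.4.** *Fix a finite field $\mathbb F$. Let $P$ be a simple matroid of rank at most three with $n\ge2$ elements, represented over the extension of $\mathbb F$ of degree $m$. Let $\beta\ge3m\lceil\log_2n\rceil$ be a sufficiently large integer. In time $2^{O(\beta^2)}$ one can construct an $\mathbb F$-represented matroid $N$ with $O(n\beta)$ elements and an integer $H=O(\beta)$ such that*
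$$\sigma_N(E(N))=H+m\,\sigma_P(E(P)).$$

*Proof.* Repeated halving in (2) shows that $m\sigma_P(S)\le\beta$ for every $S\subseteq E(P)$.

**The gadget.** Put $\theta=8\beta$. There is an $\mathbb F$-represented matroid $K^+$ with $O(\theta)$ elements such that
$$\lambda(Y)\ge\min\{|Y|,\ |E(K^+)-Y|,\ \theta\}\quad\text{for all }Y. \tag{3}$$
To see this, take a uniformly random $k\times2k$ matrix, where $k$ is a sufficiently large constant multiple of $\theta$. A fixed $k\times s$ submatrix has rank at most $\min(k,s)-c$ with probability $O(|\mathbb F|^{-c(c+|k-s|)})$. By a union bound, the following hold with positive probability:

- every set of at most $2\theta$ columns is independent and has a spanning complement;
- every set of at least $k$ columns has rank at least $k-\theta$.

Together they imply (3). We find such a matrix by exhaustive search. By (3), every set of at most $\theta$ elements is independent and has a spanning complement.

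Distinguish $m$ elements of $K^+$, let $V$ be their span, and let $K$ be the set of the other elements. Compute $H=\sigma_{K^+}(K)$ using (2). Then $H\le|K|=O(\beta)$.

**The matroid.** Each point $p$ of $P$ defines an $m$-dimensional $\mathbb F$-subspace $V_p\subseteq\mathbb F^{3m}$, and $\dim\sum_{p\in S}V_p=m\,r_P(S)$. For every $p$, take a copy of the space of $K^+$ and identify its subspace $V$ with $V_p$, making no other identifications. Let $N$ consist of the resulting copies $K_p$ of $K$.

Partitions that keep each $K_p$ intact have their connectivity multiplied by $m$. This proves the inequality $\le$.

For the other inequality, we prove the following by induction on $|X|$. *If $S\subseteq E(P)$ is nonempty and $X$ is obtained from $\bigcup_{p\in S}K_p$ by removing $\delta$ elements, then*
$$\sigma_N(X)\ge H+m\,\sigma_P(S)-\delta. \tag{4}$$

Write $X_p=X\cap K_p$. We have $\sigma_N(X_p)\ge H-|K_p-X_p|$, which settles the case $|S|=1$. It also settles the case $|S|\ge2$ and $\delta\ge2\beta$, because then some $X_p$ misses at most $\delta/2\le\delta-\beta$ elements. So assume that $|S|\ge2$ and $\delta<2\beta$. Let $(A,B)$ be an optimal partition of $X$ in (2), with connectivity $\lambda$.

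*Case 1: some $X_p$ has more than $4\beta$ elements on each side.* By (3), the induced partition of $X_p$ has connectivity at least $4\beta-\delta-m\ge\beta$. Choose $p'\in S-\{p\}$, and let $\lambda'$ be the connectivity of the induced partition of $X_{p'}$. The sets $X_p$ and $X_{p'}$ are skew, since $V_p\cap V_{p'}=0$. Thus $\lambda\ge\beta+\lambda'$. Applying (2) to $X_{p'}$ and using monotonicity gives
$$\sigma_N(X)\ge\beta+\sigma_N(X_{p'})\ge\beta+H-\delta,$$
which implies (4).

*Case 2: every $X_p$ has at most $4\beta$ elements on one side.* Call this its small part, and let $s$ be the total size of the small parts. Each small part is independent modulo $V_p$. Each remaining part spans the whole copy of $K^+$, since it misses at most $\delta+4\beta+m\le\theta$ elements.

Partition $S$ into $S_A$ and $S_B$ according to the sides containing the spanning parts. Counting dimensions gives
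$$\lambda=s+m\big(r_P(S_A)+r_P(S_B)-r_P(S)\big).$$
If $S_A$ is nonempty, induction and monotonicity give $\sigma_N(A)\ge H+m\sigma_P(S_A)-\delta-s$, and likewise for $B$. When one of $S_A,S_B$ is empty, (4) follows immediately. Otherwise, it follows from (2) applied to $S$ in $P$. ∎

*Proof of Theorem 3.4(b).* Apply Lemma 5.3 over an extension of degree $m=O(\log n)$, and then apply Lemma 5.4 with $\beta=O(\log^2n)$. By Lemma 5.2, this reduces triangle partition, in quasi-polynomial time, to an instance of polynomial size with
$$d=H+m(3j-1)+1=O(\log^2n).$$
An algorithm as in (b) would therefore solve an NP-complete problem in time $2^{n^{o(1)}}$, contrary to ETH. ∎

## 6 Summary and Open Problems

Under ETH, the optimal parameter dependence for computing tree-depth is $2^{\Theta(d^2)}$. All eight recursive depth measures of matroids are at least as hard, and c\*-depth and d\*-depth are much harder. Branch-depth and c\*d\*-depth are NP-hard, as conjectured in [1].

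Our reduction for tree-depth distinguishes $d$ from $d+1$, so it leaves approximation open.

**Problem 6.1.** Can tree-depth be approximated within a constant factor in time $2^{o(d^2)}n^{O(1)}$?

Graphs of tree-width $t$ have tree-depth $O(t\log n)$, so the algorithm of [17] runs in time $n^{O(t^2)}$ on them. Theorem 3.1 excludes only exponents $o(t)$.

**Problem 6.2.** Can the tree-depth of graphs of tree-width $t$ be computed in time $n^{O(t)}$?

Finally, the square root in Theorem 3.4(b) comes from simulating a large field over a small one.

**Problem 6.3.** Can the c\*-depth of a binary matroid be computed in time $2^{2^{o(d)}}n^{O(1)}$?
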